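\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\GG}{\mathbf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bs}{\backslash}

\begin{document}

\begin{abstract}
We prove that there are closed manifolds locally isometric to
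$\SL_3(\R)/\SO(3)$ with the rational homology of the $5$-sphere. They appear
to be the first locally symmetric rational homology spheres of noncompact
type in dimension greater than three. We also obtain closed $14$-manifolds
locally isometric to $\SL_5(\R)/\SO(5)$ with the rational cohomology of their
compact dual.
\end{abstract}

\title{On locally symmetric rational homology spheres of dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Main results and discussion}

\subsection{Homology spheres of noncompact type}

Let $X$ be a symmetric space of noncompact type and $G$ the identity
component of its isometry group. We say that a manifold is \emph{modelled on}
$X$ if it is the quotient of $X$ by a torsion-free cocompact lattice of $G$.
Put $X_n=\SL_n(\R)/\SO(n)$.

Johnson \cite[Theorem 7]{Joh} showed that a rational homology sphere can only
be modelled on a real hyperbolic space or on the $5$-dimensional space $X_3$.
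Hyperbolic examples abound in dimension $3$ (see for instance \cite{CD}).
Emery \cite{Eme} proved that there is no arithmetic example of even dimension
at least $6$. To our knowledge, no example of dimension greater than $3$ has
been found in either geometry. We show that Johnson's exceptional case does
occur.

Let $n$ be an odd prime and $D$ a central division algebra of dimension $n^2$
over $\Q$. We denote by $N$ the product of the primes at which $D$ ramifies.
The possible values of $N$ are the squarefree integers with at least two prime
factors. Let $\Gamma_D$ be the group of elements of reduced norm $1$ in a
maximal order $\cO\subset D$. It is a cocompact lattice in $\SL_n(\R)$. It is
torsion-free, because the only cyclotomic field of odd degree is $\Q$, and
$\Nrd(-1)=-1$. Thus $M_D=\Gamma_D\bs X_n$ is a closed orientable manifold.

\begin{theorem}\label{thm:sphere}
Let $n=3$, and let $N=6$ or $N=10$. Then $M_D$ is a rational homology
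$5$-sphere.
\end{theorem}

For $N=6$ one can take the cyclic algebra generated by the cubic field
$\Q(\cos\frac{2\pi}9)$ and an element $u$ with $u^3=2$ that induces a
nontrivial automorphism of this field. Unlike the examples of dimension $3$,
the manifolds in Theorem \ref{thm:sphere} have higher rank, and their
fundamental groups have property (T).

The theorem has no analogue with integer coefficients.

\begin{prop}\label{prop:spin}
A rational homology sphere modelled on $X_3$ is not spin. In particular, no
manifold modelled on $X_3$ is a homology sphere over $\Z$ or over $\Z/2$.
\end{prop}

The existence of a \emph{hyperbolic} rational homology sphere of dimension
greater than $3$ is not decided here.

\subsection{Manifolds with the cohomology of the compact dual}

The complex cohomology of the compact dual $X_u$ of $X$ injects into that of
every manifold modelled on $X$. As Emery points out \cite[Section 1.3]{Eme},
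the question about spheres is a special case of a more natural one: when is
this injection bijective? For Hermitian $X$ this leads to the fake projective
planes and their relatives, studied by Prasad and Yeung \cite{PY07,PY09}.
There the Euler characteristic prescribes the volume. For $X_n$ with $n$ odd
the Euler characteristic is zero, so this constraint disappears. Our method
nevertheless gives examples in rank $4$.

\begin{theorem}\label{thm:five}
Let $n=5$ and $N=6$. Then the $14$-manifold $M_D$ has the rational cohomology
of its compact dual $\SU(5)/\SO(5)$, that is, of $S^5\times S^9$.
\end{theorem}

There is very little freedom in the choice of $N$.

\begin{theorem}\label{thm:converse}
Let $n$ be any odd prime, and suppose that $N\notin\{6,10,22\}$. Then
$\dim H^*(\Gamma\bs X_n,\Q)>\dim H^*(\SU(n)/\SO(n),\Q)$ for every lattice
$\Gamma\subset\SL_n(\R)$ commensurable with $\Gamma_D$.
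\end{theorem}

Hence, for $n=3$, we can tell whether the commensurability class of $M_D$
contains a rational homology sphere for every $N$ except $22$.

\subsection{The method and earlier work}

The Jacquet--Langlands correspondence turns any extra cohomology class of
$M_D$ into a cusp form on $\GL_n$ that is of Steinberg type at the primes
dividing $N$. This step is standard (see \cite{GR}). Calegari and Dunfield
\cite{CD} used it for $\GL_2$ to construct homology $3$-spheres.

We then exclude these cusp forms with Weil's explicit formula. This technique
comes from the discriminant bounds of Stark, Odlyzko, Serre and Poitou
\cite{Poi}, and from Mestre \cite{Mes}. It was applied to the cuspidal
cohomology of $\GL_n(\Z)$ and its congruence subgroups by Fermigier
\cite{Fer}, and with Rankin--Selberg $L$-functions by Miller \cite{Mil}. It
was developed much further by Chenevier and Lannes \cite{CL,Che}. In
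\cite{CL} one also finds the idea, due to Ta\"{\i}bi, of treating several
forms simultaneously.

Two features of $M_D$ make the resulting inequality strong enough. First, the
Euler factors of the Rankin--Selberg $L$-functions at the ramified primes are
known, and they contribute with the favourable sign. Second, duality and a
finite group of isometries of $M_D$ force the hypothetical forms to come in
families, unless they are self-dual. The self-dual forms are treated
separately.

The proofs are unconditional, and the numerical work fits in two small tables.
For $n=3$ the relevant conductors, $36$ and $100$, lie in the range of the
machine computations of \cite{GKTV}, which we do not use. For $n=5$ the
conductor is $1296$, and we know of no computation that reaches it.
Theorem \ref{thm:converse} uses functorial lifts to produce cohomology, in the
manner of Labesse and Schwermer \cite{LS}.

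\section{Reduction to cusp forms}\label{sec:reduction}

Write $n=2r+1$. For an integer $k\ge1$, let $I_k$ be the representation of the
Weil group of $\R$ induced from the character $(z/\bar z)^k$ of $\CC^\times$.
Its determinant is $\sgn$. Let $\cA=\cA(n,N)$ be the set of cuspidal
automorphic representations $\Pi$ of $\GL_n$ over $\Q$, with trivial central
character, such that:
\begin{enumerate}[(i)]
\item $\Pi_p$ is unramified for $p\nmid N$;
\item for $p\mid N$, $\Pi_p$ is the twist of the Steinberg representation
$\St_n$ by an unramified character $\alpha_p^{v_p\circ\det}$ (so that
$\alpha_p^n=1$);
\item the Langlands parameter of $\Pi_\infty$ is
$\phi=I_1\oplus\dots\oplus I_r\oplus\sgn^r$.
\end{enumerate}
We set $\alpha(\Pi)=(\alpha_p)_{p\mid N}$. The set $\cA$ is stable under the
contragredient $\Pi\mapsto\Pi^\vee$, which inverts $\alpha$.

\begin{prop}\label{prop:reduction}
\begin{enumerate}[(a)]
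\item If $\cA$ is empty, then $M_D$ has the same Betti numbers as
$X_u=\SU(n)/\SO(n)$.
\item If $\Pi\in\cA$ and $\alpha(\Pi)\neq1$, then for each $j=1,\dots,n-1$
there is a $\Pi_j\in\cA$ with $\alpha(\Pi_j)=\alpha(\Pi)^j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\GG=\PGL_1(D)$. Since $n$ is odd, $\GG(\R)=\PGL_n(\R)=\SL_n(\R)$. Let
$K_p$ be the image of $\cO_p^\times$ in $\GG(\Q_p)$, and $K=\prod_pK_p$. Then
$\GG(\Q)\cap K=\cO^\times/\{\pm1\}=\Gamma_D$. We have
$\Nrd(D^\times)=\Q^\times$ and $\Nrd(\cO_p^\times)=\Z_p^\times$, so strong
approximation for $\SL_1(D)$ gives
\begin{align}\label{eq:adelic}
M_D=\GG(\Q)\bs\GG(\A)/\SO(n)K.
\end{align}
Matsushima's formula \cite[Chapter VII]{BW} reads
\begin{align}\label{eq:matsushima}
H^*(M_D,\CC)=\bigoplus_\sigma
H^*(\mathfrak{sl}_n,\SO(n);\sigma_\infty)\otimes\sigma_{\mathrm f}^K,
\end{align}
where $\sigma$ runs, with multiplicity, over the irreducible summands of
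$L^2(\GG(\Q)\bs\GG(\A))$. The only $K$-invariant character among them is the
trivial one, and it contributes $H^*(X_u,\CC)$. For the other summands we use
two known results.

The first is the Jacquet--Langlands correspondence \cite[Theorem 5.1]{Bad}.
As $n$ is prime, $D_p$ is a division algebra for every $p\mid N$, and the
discrete spectrum of $\GL_n$ consists of characters and cuspidal
representations \cite{MW}. The correspondence therefore takes the following
form. The summands $\sigma$ that are not characters have multiplicity one.
They correspond bijectively to the cuspidal $\Pi$ with trivial central
character that are square integrable at all $p\mid N$. We have
$\sigma_v=\Pi_v$ at every place $v\nmid N$, including $\infty$. For $p\mid N$
we have $\sigma_p=\chi\circ\Nrd$ if and only if
$\Pi_p=\St_n\otimes(\chi\circ\det)$.

The second is that $\PGL_n(\R)$ has exactly one generic irreducible unitary
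representation with nonzero $(\mathfrak{sl}_n,\SO(n))$-cohomology, namely the
one with parameter $\phi$ (see \cite[Section 3.5]{Clo90}). Recall that the
local components of a cuspidal representation are generic.

For $p\mid N$ the subgroup $K_p$ is normal in $\GG(\Q_p)$, and $v_p\circ\Nrd$
identifies the quotient with $\Z/n$. Hence $\sigma_p^{K_p}\neq0$ exactly when
$\sigma_p$ is an unramified character. It follows that the nonzero terms of
\eqref{eq:matsushima} with $\sigma$ nontrivial are indexed by $\cA$. This
proves (a).

The finite group $\Delta=\prod_{p\mid N}\GG(\Q_p)/K_p$ acts on
\eqref{eq:adelic} by right translations. It acts trivially on
$H^*(X_u,\CC)$, and through the character $\alpha(\Pi)$ on the term indexed by
$\Pi$. Since $\Delta$ preserves $H^*(M_D,\Q)$, the set of its characters that
occur in $H^*(M_D,\CC)$ is stable under Galois conjugation. This proves (b).
\end{proof}

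\section{A lower bound for the conductor}\label{sec:bound}

Let $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and
$\Gamma_\CC(s)=\Gamma_\R(s)\Gamma_\R(s+1)$. In this section $n\ge2$ is any
integer, and we put
\begin{align*}
\gamma_n(s)=\Gamma_\R(s)^{\lceil n/2\rceil}\,
\Gamma_\R(s+1)^{\lfloor n/2\rfloor}\prod_{k=1}^{n-1}\Gamma_\CC(s+k)^{n-k}.
\end{align*}

We use Odlyzko's test function $g_1$. It is even, vanishes outside
$[-\pi,\pi]$, and is given on $[0,\pi]$ by
\begin{align*}
g_1(x)=\Bigl(1-\frac x\pi\Bigr)\cos x+\frac{\sin x}\pi .
\end{align*}
It equals $2/\pi$ times the convolution square of the restriction of $\cos$ to
$[-\pi/2,\pi/2]$, so both $g_1$ and its Fourier transform are nonnegative. It
is of class $C^2$ and decreases on $[0,\pi]$.

For $\omega>0$ let $g(x)=g_1(\omega x)$. For a power $q$ of a prime $p$ let
\begin{align*}
w_\omega(q)=\frac{4\log p}{q+1}\,g(\log q).
\end{align*}
Let $\psi=\Gamma'/\Gamma$ and $A_k=\log\pi-\psi(\frac{k+1}2)$. Define
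\begin{align*}
B_k&=A_k-\int_0^\infty\frac{(1-g(x))e^{-kx}}{\sinh x}\,dx,\qquad
S=\int_0^\infty\frac{g(x)}{1+\cosh x}\,dx,\\
E_n(\omega)&=nB_0+2\sum_{k=1}^{n-1}(n-k)B_k+
\begin{cases}S&\text{if $n$ is odd,}\\0&\text{if $n$ is even.}\end{cases}
\end{align*}

\begin{prop}\label{prop:bound}
Let $h,N\ge1$ be integers, and let
$L(s)=\exp\sum_{p}\sum_{m\ge1}c(p^m)p^{-ms}/m$, where all $c(p^m)\ge0$ and the
series converges for $\re s>1$. Suppose that
\begin{align*}
Z(s)=\bigl(N^{n(n-1)s/2}\,\gamma_n(s)\bigr)^{h^2}L(s)
\end{align*}
continues holomorphically to $\CC$, apart from poles of order at most $h$ at
$0$ and $1$. Suppose also that $Z$ is bounded at infinity in vertical strips,
and that $Z(1-s)/Z(s)$ is constant. Then for every $\omega>0$,
\begin{align}\label{eq:bound}
n(n-1)\log N\ge E_n(\omega)-\frac{16}{\pi\omega h}
+\frac1{h^2}\sum_qc(q)w_\omega(q),
\end{align}
where $q$ runs over the prime powers.
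\end{prop}

\begin{proof}
Let $F(x)=g(x)/\cosh(x/2)$ and $\Phi(s)=\int_\R F(x)e^{(s-1/2)x}dx$. The
explicit formula (see \cite[Section I]{Mes}, \cite{Poi}) states that
\begin{multline}\label{eq:explicit}
\sum_\rho\Phi(\rho)=h\bigl(\Phi(0)+\Phi(1)\bigr)
+h^2\bigl(n(n-1)\log N+J\bigr)\\
-2\sum_{q=p^m}c(q)\frac{\log p}{\sqrt q}F(\log q).
\end{multline}
Here $\rho$ runs over the zeros of $(s(s-1))^hZ(s)$, and $J$ is the sum, over
the factors $\Gamma_\R(s+a)$ of $\gamma_n$, of the numbers
\begin{align*}
J_a=-\log\pi+\int_0^\infty\Bigl(\frac{e^{-2x}}x
-\frac{2F(x)e^{-(a+1/2)x}}{1-e^{-2x}}\Bigr)dx .
\end{align*}

The zeros $\rho$ lie in the strip $0\le\re s\le1$. At a boundary point of this
strip with imaginary part $t$, we have $\re\Phi=\int_\R g(x)\cos(tx)\,dx\ge0$.
Moreover $\Phi$ tends to $0$ at infinity in the strip. By the minimum
principle $\re\Phi\ge0$ on the whole strip. Hence the right-hand side of
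\eqref{eq:explicit}, which is real, is nonnegative.

Gauss's formula
$\psi(s/2)=\int_0^\infty\bigl(e^{-2x}/x-2e^{-sx}/(1-e^{-2x})\bigr)dx$ gives
$J_k+J_{k+1}=-2B_k$. We also have
$J_1-J_0=\int_0^\infty F(x)/\cosh(x/2)\,dx=2S$. Therefore $J=-E_n(\omega)$.
Finally, $\Phi(0)+\Phi(1)=4\int_0^\infty g=16/(\pi\omega)$, and
$2q^{-1/2}F(\log q)\log p=w_\omega(q)$. Dividing \eqref{eq:explicit} by $h^2$
yields \eqref{eq:bound}.
\end{proof}

We now estimate the terms of \eqref{eq:bound}. On $[0,\pi]$ we have
$g_1''+g_1=\frac2\pi\sin x$. Taking Laplace transforms, we find for $m\ge1$
\begin{align}\label{eq:em}
e_m:=\int_0^\infty(1-g(x))e^{-mx}dx
=\frac{\omega^2}{m(m^2+\omega^2)}
-\frac{2\omega^3(1+e^{-\pi m/\omega})}{\pi(m^2+\omega^2)^2}.
\end{align}
In particular
$e_*:=\sum_{m\ge5}e_m\le\omega^2\sum_{m\ge5}m^{-3}<0.0244\,\omega^2$. This
gives the bounds in Table \ref{tab:em}.

\begin{table}[ht]
\centering
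\begin{tabular}{cccccc}
$\omega$&$e_1$&$e_2$&$e_3$&$e_4$&$e_*$\\ \hline
$3/4$&0.2484&0.0488&0.0167&0.0076&0.0138\\
$2/5$&0.1077&0.0169&0.0054&0.0024&0.0040\\[6pt]
\end{tabular}
\caption{Upper bounds for the integrals \eqref{eq:em}}
\label{tab:em}
\end{table}

With $\gamma$ denoting Euler's constant, we have
$A_0=\log4\pi+\gamma\approx3.108240$, $A_1=\log\pi+\gamma\approx1.721946$ and
$A_{k+2}=A_k-2/(k+1)$. Hence $a_n=nA_0+2\sum_{k=1}^{n-1}(n-k)A_k$ satisfies
\begin{align*}
a_3>18.4289,\qquad a_4>28.6414,\qquad a_5>39.7371 .
\end{align*}
Expanding $1/\sinh x$ gives $B_k=A_k-2(e_{k+1}+e_{k+3}+\cdots)$. The function
$1/(1+\cosh x)$ has integral $1$ on $[0,\infty)$. With $u=e^{-x}$ it equals
$2u/(1+u)^2$, which is at most $2(u-2u^2+3u^3)$. So
$S\ge1-2(e_1-2e_2+3e_3)$, and we obtain
\begin{align*}
E_3&\ge a_3+1-2(4e_1+2e_2+8e_3+4e_4+5e_*),\\
E_4&\ge a_4-2(4e_1+6e_2+8e_3+8e_4+8e_*),\\
E_5&\ge a_5+1-2(6e_1+6e_2+14e_3+12e_4+13e_*).
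\end{align*}
By Table \ref{tab:em},
\begin{align}\label{eq:E}
E_3(\tfrac34)>16.78,\quad E_4(\tfrac34)>25.45,\quad
E_5(\tfrac34)>36.16,\quad E_5(\tfrac25)>38.92 .
\end{align}

For $q=2,3,4,5$ the number $w_{3/4}(q)$ exceeds $0.815$, $0.807$, $0.340$,
$0.554$ respectively. Define
\begin{align*}
P_n(N)=\sum_{p\mid N}\ \sum_{q=p^m}(1+q^{-1}+\dots+q^{1-n})\,w_{3/4}(q).
\end{align*}
Keeping only the terms with $q\le5$, we get
\begin{align}\label{eq:P}
P_3(10)>2.55,\qquad P_4(6)>3.17,\qquad P_5(6)>3.23 .
\end{align}
Since $g_1$ decreases, we have $w_\omega\ge w_{3/4}$ whenever $\omega\le3/4$.

\section{Proof of Theorems \ref{thm:sphere} and \ref{thm:five}}

The space $\SU(3)/\SO(3)$ has the rational cohomology of $S^5$, and
$\SU(5)/\SO(5)$ has that of $S^5\times S^9$. In both cases the Betti numbers
determine the ring, by Poincar\'e duality. In view of Proposition
\ref{prop:reduction}(a), the two theorems follow from the next statement.

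\begin{prop}
The sets $\cA(3,6)$, $\cA(3,10)$ and $\cA(5,6)$ are empty.
\end{prop}

\begin{proof}
\emph{Rankin--Selberg products.}
Let $\Sigma$ be a set of $h$ distinct elements of $\cA=\cA(n,N)$, and consider
the product of completed $L$-functions
\begin{align*}
Z(s)=\prod_{\Pi,\Pi'\in\Sigma}\Lambda(s,\Pi\times\Pi'^\vee).
\end{align*}
The Euler product of each factor converges absolutely for $\re s>1$. A factor
is entire if $\Pi\not\cong\Pi'$, and otherwise its only poles are simple ones
at $0$ and $1$. It is bounded at infinity in vertical strips, and it satisfies
a functional equation that exchanges $\Pi$ and $\Pi'$. Its local factors are
those of the tensor products of the Langlands parameters. For these facts see
\cite{JPSS,MW,GS}, or the summary in \cite{Che}.

At the real place we have $I_k\otimes I_l=I_{k+l}\oplus I_{|k-l|}$, where
$I_0=1\oplus\sgn$. Therefore
\begin{align*}
\phi\otimes\phi^\vee=1^{\oplus(r+1)}\oplus\sgn^{\oplus r}\oplus
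\bigoplus_{k=1}^{n-1}I_k^{\oplus(n-k)}.
\end{align*}
Since $L(s,I_k)=\Gamma_\CC(s+k)$, the archimedean factor is $\gamma_n(s)$.

Let $p\mid N$. Denote by $[d]$ the parameter of $\St_d$, which is the
$d$-dimensional irreducible representation of $\SL_2$. It has conductor
$p^{d-1}$ and $L$-factor $(1-p^{-s-(d-1)/2})^{-1}$. We have
$[n]\otimes[n]=[1]\oplus[3]\oplus\dots\oplus[2n-1]$. So the pair
$\Pi_p\times\Pi_p'^\vee$ has conductor $p^{n(n-1)}$ and $L$-factor
\begin{align*}
\prod_{j=0}^{n-1}\bigl(1-\alpha_p(\Pi)\overline{\alpha_p(\Pi')}\,
p^{-s-j}\bigr)^{-1}.
\end{align*}

For $p\nmid N$ let $t_p(\Pi)$ be the Satake parameter of $\Pi_p$. That of
$\Pi_p^\vee$ is its complex conjugate, since $\Pi$ is unitary. Thus $Z$
satisfies the hypotheses of Proposition \ref{prop:bound}, with
\begin{align*}
c(p^m)=\begin{cases}
\bigl|\sum_{\Pi\in\Sigma}\tr\,(t_p(\Pi)^m)\bigr|^2&\text{if }p\nmid N,\\[3pt]
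\bigl|\sum_{\Pi\in\Sigma}\alpha_p(\Pi)^m\bigr|^2\,
\sum_{j=0}^{n-1}p^{-jm}&\text{if }p\mid N.
\end{cases}
\end{align*}
Suppose that
$\bigl|\frac1h\sum_{\Pi\in\Sigma}\alpha_p(\Pi)^m\bigr|^2\ge\kappa$ for all
$p\mid N$ and $m\ge1$. Then for $\omega\le3/4$ we obtain
\begin{align}\label{eq:main}
n(n-1)\log N\ge E_n(\omega)-\frac{16}{\pi\omega h}+\kappa P_n(N).
\end{align}

\medskip
\emph{Forms that are not self-dual.}
Suppose that $\Pi\in\cA$ and $\Pi\not\cong\Pi^\vee$. If $\alpha(\Pi)=1$, take
$\Sigma=\{\Pi,\Pi^\vee\}$. Then \eqref{eq:main} holds with $h=2$ and
$\kappa=1$.

If $\alpha(\Pi)\neq1$, take for $\Sigma$ the representations
$\Pi_1,\dots,\Pi_{n-1}$ of Proposition \ref{prop:reduction}(b). They are
distinct, because $\alpha(\Pi)$ has order $n$. For an $n$-th root of unity
$\beta$, the sum $\beta+\dots+\beta^{n-1}$ equals $n-1$ or $-1$. So
\eqref{eq:main} holds with $h=n-1$ and $\kappa=(n-1)^{-2}$.

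For $n=3$ both cases give \eqref{eq:main} with $h=2$ and $\kappa=1/4$. Table
\ref{tab:cases}, which uses \eqref{eq:E} and \eqref{eq:P}, shows that
\eqref{eq:main} is false in every case. Hence every $\Pi\in\cA$ is self-dual.
In particular $\alpha(\Pi)=1$, as $n$ is odd.

\begin{table}[ht]
\centering
\begin{tabular}{cccccll}
$n$&$N$&$h$&$\kappa$&$\omega$&left side&right side\\ \hline
3&6&2&$1/4$&$3/4$&$<10.76$&$>16.78-3.40=13.38$\\
3&10&2&$1/4$&$3/4$&$<13.82$&$>16.78-3.40+0.63=14.01$\\
5&6&2&$1$&$3/4$&$<35.84$&$>36.16-3.40+3.23=35.99$\\
5&6&4&$1/16$&$2/5$&$<35.84$&$>38.92-3.19+0.20=35.93$\\[6pt]
\end{tabular}
\caption{The two sides of \eqref{eq:main}}
\label{tab:cases}
\end{table}

\medskip
\emph{Self-dual forms for $n=3$.}
By \cite[Theorem A]{Ram}, a self-dual cuspidal representation $\Pi$ of $\GL_3$
with trivial central character is the adjoint lift $\Ad(\tau)$ of a cuspidal
representation $\tau$ of $\GL_2$. Suppose that $\Pi\in\cA$, and compare the
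local parameters. For $p\nmid N$, $\tau_p$ is a twist of an unramified
representation. For $p\mid N$ it is a twist of $\St_2$. Finally $\tau_\infty$
is a twist of the discrete series of weight $2$.

After twisting $\tau$ by a Dirichlet character, we may assume that the twists
at all finite places are unramified. The central character of $\tau$ is then a
power of the norm, and a further twist makes it trivial. Now $\tau$ comes from
a cusp form of weight $2$ on $\Gamma_0(N)$. This is impossible, because the
modular curves $X_0(6)$ and $X_0(10)$ have genus $0$.

\medskip
\emph{Self-dual forms for $n=5$.}
Let $\Pi\in\cA(5,6)$ be self-dual. We apply Proposition \ref{prop:bound}, with
$4$ in place of $n$ and with $h=1$, to
\begin{align*}
Z(s)=\Gamma_\R(s)\zeta(s)\,\Lambda(s,\Pi)\,\Lambda(s,\Pi,\wedge^2).
\end{align*}
The function $\Lambda(s,\Pi,\wedge^2)$ is entire because $5$ is odd
\cite{Kim}. It satisfies the usual functional equation \cite{Sha} and is
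bounded in vertical strips \cite{GS}. Its local $L$-factors and conductors are
those of the exterior squares of the local parameters \cite{Sha,Hen}. So $Z$
has the required analytic properties.

At the real place $\phi=I_1\oplus I_2\oplus1$, and
\begin{align*}
1\oplus\phi\oplus\wedge^2\phi=1^{\oplus2}\oplus\sgn^{\oplus2}\oplus
I_1^{\oplus3}\oplus I_2^{\oplus2}\oplus I_3 .
\end{align*}
The corresponding factor is $\gamma_4(s)$. At $p=2$ and $p=3$ we have
\begin{align*}
[1]\oplus[5]\oplus\wedge^2[5]=[1]\oplus[3]\oplus[5]\oplus[7].
\end{align*}
Hence the conductor is $6^{12}$, and $c(q)=1+q^{-1}+q^{-2}+q^{-3}$ when $q$ is
a power of $2$ or $3$.

Let $p\ge5$. A self-dual cohomological cuspidal representation of $\GL_5$ over
$\Q$ is tempered at its unramified primes \cite{Clo13}. The matrix
$t=t_p(\Pi)^m$ is conjugate to its inverse and has determinant $1$. Its
eigenvalues are therefore of the form $1,x^{\pm1},y^{\pm1}$ with $|x|=|y|=1$,
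and
\begin{align*}
c(p^m)=1+\tr t+\tr\wedge^2t=(2+x+x^{-1})(2+y+y^{-1})\ge0 .
\end{align*}
Proposition \ref{prop:bound} with $\omega=3/4$ now gives
\begin{align*}
12\log6\ge E_4(\tfrac34)-\frac{64}{3\pi}+P_4(6)>25.45-6.80+3.17=21.82 .
\end{align*}
This is false, since $12\log6<21.51$.
\end{proof}

\begin{rmk}
For odd $p$, every irreducible $2$-dimensional representation of the Weil
group of $\Q_p$ is induced from a character. An adjoint lift is therefore
never supercuspidal at $p$. Consequently, for $n=3$, such lifts contribute no
cohomology to the congruence covers of $M_D$ of level $3^k$ when $N=6$, or of
level $5^k$ when $N=10$. We do not know whether these towers consist entirely
of rational homology spheres, as does the tower of \cite{CD}. The conductors
soon become too large for Proposition \ref{prop:bound}.
\end{rmk}

\section{Proof of Theorem \ref{thm:converse}}

We first check that there is a newform of weight $2$ on $\Gamma_0(N)$. If $N$
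has an even number of prime factors, the number of such newforms is the genus
of the Shimura curve of discriminant $N$. This genus is zero only for
$N=6,10,22$ (see \cite{Voi}). Otherwise the number of newforms is one less
than the class number of the definite quaternion algebra of discriminant $N$.
This class number is $1$ only for the primes $2,3,5,7,13$ (see
\cite[Chapter V]{Vig}), whereas $N$ is composite.

Let $\tau$ be the representation of $\GL_2$ generated by such a newform. For
$p\mid N$, $\tau_p$ is the twist of $\St_2$ by an unramified character of
order at most $2$. In particular $\tau$ has no complex multiplication. Hence
$\Pi=\Sym^{n-1}\tau$ exists as a cuspidal representation of $\GL_n$, by
\cite{GJ} for $n=3$ and by \cite{NT} in general. Its local parameters show
that $\Pi\in\cA(n,N)$ and $\alpha(\Pi)=1$. Let $\sigma$ be the corresponding
representation of $\GG(\A)$, as in Section \ref{sec:reduction}. Then
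$\sigma_p$ is trivial for $p\mid N$.

A lattice $\Gamma$ commensurable with $\Gamma_D$ is contained in $\GG(\Q)$,
because $\GG$ is adjoint \cite{Bor}. It is relatively compact in
$\GG(\A_{\mathrm f})$. So it lies in a product $K'=\prod_pK'_p$ of maximal
compact subgroups, with $K'_p=K_p$ for almost all $p$. For $p\mid N$ we have
$K'_p=\GG(\Q_p)$. For $p\nmid N$ the group $K'_p$ is the stabilizer of a point
of the building, so it contains an Iwahori subgroup. In both cases every unit
of $\Z_p$ is the reduced norm of an element of $D_p^\times$ with image in
$K'_p$. Therefore \eqref{eq:adelic} and \eqref{eq:matsushima} hold for
$\Gamma'=\GG(\Q)\cap K'$, with $K'$ in place of $K$.

We claim that $\sigma_{\mathrm f}^{K'}\neq0$. Only the primes $p\nmid N$ need
an argument. There $\sigma_p$ is generic and unramified, so it is the full
(unnormalized) induction of an unramified character $\chi$ of a Borel subgroup
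$B$. This character is trivial on the compact group $B\cap K'_p$. Hence the
function $bk\mapsto\chi(b)$ on $BK'_p$, extended by zero, is a nonzero
$K'_p$-fixed vector. This proves the claim.

It follows that $H^*(\Gamma'\bs X_n,\CC)$ is strictly larger than
$H^*(X_u,\CC)$. Since $\Gamma$ has finite index in $\Gamma'$, this cohomology
injects into $H^*(\Gamma\bs X_n,\CC)$. \qed

\section{Proof of Proposition \ref{prop:spin}}

The argument belongs to the topology of irreducible $\SO(3)$-structures on
$5$-manifolds (see \cite{ABF}), and we claim no novelty for it.

Let $M=\Gamma\bs X_3$, and let $E$ be the vector bundle of rank $3$ associated
with the principal $\SO(3)$-bundle $\Gamma\bs\SL_3(\R)\to M$. Then
$TM=\Sym^2_0E$, the traceless symmetric square. The diagonal subgroup
$(\Z/2)^2\subset\SO(3)$ detects the mod $2$ cohomology of $B\SO(3)$, and as a
representation of this subgroup $\Sym^2_0\R^3$ is the sum of $\R^3$ and two
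trivial lines. So $V$ and $\Sym^2_0V$ have the same Stiefel--Whitney classes,
for every oriented bundle $V$ of rank $3$.

Suppose that $M$ is spin. Then the structure group of $E$ lifts to $\SU(2)$.
The $5$-skeleton of $B\SU(2)$ is $S^4$, so $E$ is the pullback of a bundle $V$
on $S^4$. The only obstruction to finding two independent sections of
$\Sym^2_0V$ over $S^4$ is its fourth Stiefel--Whitney class. This class equals
that of $V$, which is zero. Hence $M$ carries two everywhere independent
vector fields.

By a theorem of Atiyah \cite{Ati}, a closed oriented $5$-manifold with two
such fields has $b_0+b_2+b_4$ even. For a rational homology sphere this sum is
$1$. So a rational homology sphere modelled on $X_3$ is not spin, and in
particular it has $H^2(M,\Z/2)\neq0$. The second assertion follows, since a
homology sphere over $\Z$ or $\Z/2$ is a rational homology sphere with
$H^2(M,\Z/2)=0$. \qed

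\begin{thebibliography}{99}

\bibitem{ABF} I.~Agricola, J.~Becker-Bender and T.~Friedrich, \emph{On the
topology and the geometry of $\SO(3)$-manifolds}, Ann. Global Anal. Geom.
\textbf{40} (2011).

\bibitem{Ati} M.~F. Atiyah, \emph{Vector fields on manifolds},
Arbeitsgemeinschaft f\"ur Forschung des Landes Nordrhein-Westfalen, Heft 200,
Westdeutscher Verlag, 1970.

\bibitem{Bad} A.~I. Badulescu, \emph{Global Jacquet--Langlands correspondence,
multiplicity one and classification of automorphic representations}, Invent.
Math. \textbf{172} (2008).

\bibitem{Bor} A.~Borel, \emph{Density and maximality of arithmetic subgroups},
J. Reine Angew. Math. \textbf{224} (1966).

\bibitem{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete
subgroups, and representations of reductive groups}, 2nd ed., Amer. Math.
Soc., 2000.

\bibitem{CD} F.~Calegari and N.~M. Dunfield, \emph{Automorphic forms and
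rational homology $3$-spheres}, Geom. Topol. \textbf{10} (2006).

\bibitem{Che} G.~Chenevier, \emph{An automorphic generalization of the
Hermite--Minkowski theorem}, Duke Math. J. \textbf{169} (2020).

\bibitem{CL} G.~Chenevier and J.~Lannes, \emph{Automorphic forms and even
unimodular lattices}, Springer, 2019.

\bibitem{Clo90} L.~Clozel, \emph{Motifs et formes automorphes: applications du
principe de fonctorialit\'e}, Automorphic forms, Shimura varieties, and
$L$-functions, Vol.~I, Academic Press, 1990.

\bibitem{Clo13} L.~Clozel, \emph{Purity reigns supreme}, Int. Math. Res. Not.
(2013).

\bibitem{Eme} V.~Emery, \emph{On compact hyperbolic manifolds of Euler
characteristic two}, Algebr. Geom. Topol. \textbf{14} (2014), arXiv:1304.3509.

\bibitem{Fer} S.~Fermigier, \emph{Annulation de la cohomologie cuspidale de
sous-groupes de congruence de $\GL_n(\Z)$}, Math. Ann. \textbf{306} (1996).

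\bibitem{GKTV} B.~van Geemen, W.~van der Kallen, J.~Top and A.~Verberkmoes,
\emph{Hecke eigenforms in the cohomology of congruence subgroups of
$\SL(3,\Z)$}, Experiment. Math. \textbf{6} (1997).

\bibitem{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic
representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{11} (1978).

\bibitem{GS} S.~Gelbart and F.~Shahidi, \emph{Boundedness of automorphic
$L$-functions in vertical strips}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{GR} H.~Grobner and A.~Raghuram, \emph{On some arithmetic properties
of automorphic forms of $\GL_m$ over a division algebra}, Int. J. Number
Theory \textbf{10} (2014).

\bibitem{Hen} G.~Henniart, \emph{Correspondance de Langlands et fonctions $L$
des carr\'es ext\'erieur et sym\'etrique}, Int. Math. Res. Not. (2010).

\bibitem{JPSS} H.~Jacquet, I.~I. Piatetski-Shapiro and J.~A. Shalika,
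\emph{Rankin--Selberg convolutions}, Amer. J. Math. \textbf{105} (1983).

\bibitem{Joh} F.~E.~A. Johnson, \emph{Locally symmetric homology spheres and
an application of Matsushima's formula}, Math. Proc. Cambridge Philos. Soc.
\textbf{91} (1982).

\bibitem{Kim} H.~H. Kim, \emph{Langlands--Shahidi method and poles of
automorphic $L$-functions: application to exterior square $L$-functions},
Canad. J. Math. \textbf{51} (1999).

\bibitem{LS} J.-P. Labesse and J.~Schwermer, \emph{On liftings and cusp
cohomology of arithmetic groups}, Invent. Math. \textbf{83} (1986).

\bibitem{Mes} J.-F. Mestre, \emph{Formules explicites et minorations de
conducteurs de vari\'et\'es alg\'ebriques}, Compositio Math. \textbf{58}
(1986).

\bibitem{Mil} S.~D. Miller, \emph{The highest-lowest zero and other
applications of positivity}, Duke Math. J. \textbf{112} (2002).

\bibitem{MW} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel
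de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem{NT} J.~Newton and J.~A. Thorne, \emph{Symmetric power functoriality
for holomorphic modular forms, I and II}, Publ. Math. Inst. Hautes \'Etudes
Sci. \textbf{134} (2021).

\bibitem{Poi} G.~Poitou, \emph{Sur les petits discriminants}, S\'eminaire
Delange--Pisot--Poitou \textbf{18} (1976/77), expos\'e 6.

\bibitem{PY07} G.~Prasad and S.-K. Yeung, \emph{Fake projective planes},
Invent. Math. \textbf{168} (2007).

\bibitem{PY09} G.~Prasad and S.-K. Yeung, \emph{Arithmetic fake projective
spaces and arithmetic fake Grassmannians}, Amer. J. Math. \textbf{131} (2009).

\bibitem{Ram} D.~Ramakrishnan, \emph{An exercise concerning the selfdual cusp
forms on $\GL(3)$}, Indian J. Pure Appl. Math. \textbf{45} (2014).

\bibitem{Sha} F.~Shahidi, \emph{A proof of Langlands' conjecture on Plancherel
measures; complementary series for $p$-adic groups}, Ann. of Math.
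\textbf{132} (1990).

\bibitem{Vig} M.-F. Vign\'eras, \emph{Arithm\'etique des alg\`ebres de
quaternions}, Lecture Notes in Math. 800, Springer, 1980.

\bibitem{Voi} J.~Voight, \emph{Shimura curves of genus at most two}, Math.
Comp. \textbf{78} (2009).

\end{thebibliography}

\end{document}
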